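# Étale fundamental groups in characteristic $p$ that are not completions of finitely generated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grothendieck expected the prime-to-$p$ homotopy type of a variety in characteristic $p$ to be that of a finite polyhedron. The counterexamples of Hu and Zhang are birational to liftable varieties. We show that the expectation fails for fundamental groups of surfaces, and that the failure persists under shrinking, covering and alteration. For every $p$ we construct a smooth projective surface $S$ such that, for every $\ell\ne p$ and every normal variety $Y$ dominating $S$, the pro-$\ell$ fundamental group of $Y$ is not the pro-$\ell$ completion of a finitely generated group. We also prove that on every variety of dimension at least two, the pro-$\ell$ fundamental group of every sufficiently small open subset is not even a retract of such a completion.

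## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $\ell\neq p$ is a prime. A variety is an integral separated $k$-scheme of finite type. We write $\pi^\ell(Y)$ for the maximal pro-$\ell$ quotient of the étale fundamental group. A pro-$\ell$ group is **of discrete origin** if it is isomorphic to the pro-$\ell$ completion of a finitely generated group.

In his letter to Breen [Gr, Appendix, §17], Grothendieck proposed that the prime-to-$p$ homotopy types of $k$-schemes of finite type should be those of finite polyhedra. He foresaw "supplementary amusement, or even mystery" for "the varieties which, even birationally, resist being lifted to characteristic $0$". His expectation implies that $\pi^\ell(Y)$ is always of discrete origin. This holds for smooth curves and for liftable smooth proper varieties [SGA1, X, XIII].

### Previous results

* Di, Hu and Zhang [DHZ] proposed finiteness and finite domination of the étale homotopy type as obstructions to lifting. They gave criteria when $\pi^\ell$ is finite, but no example.
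* Hu and Zhang [HZ] found smooth projective varieties whose $\mathbb Q_\ell$-cohomology ring has no $\mathbb Q$-form, disproving the expectation. Their examples are blow-ups of $E\times E\times\mathbb P^1$, with $E$ an elliptic curve, and of $\mathbb P^9$. Thus they are birational to liftable varieties, and their $\pi^\ell$ is of discrete origin. Hu and Wang [HW] showed that this is the only obstruction to $\ell$-adic finiteness for smooth proper varieties with $\pi^\ell=1$.
* Esnault, Srinivas and Stix [ESS] found smooth projective $X$ admitting no homomorphism $\Gamma\to\pi_1(X)$, with $\Gamma$ finitely generated and dense image, that computes the prime-to-$p$ completion of *every* open subgroup. Their example from the Roquette curve uses a quotient of order divisible by $p$. It does not decide whether $\pi^\ell(X)$, or the prime-to-$p$ quotient of $\pi_1(X)$, is always the completion of a finitely generated group.
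* Van Dobben de Bruyn [vD] found a surface that is not dominated by any liftable smooth proper variety. His obstruction concerns lifting morphisms and line bundles, rather than the abstract homotopy type.

### New results

**Theorem A.** *There is a smooth projective surface $S$, defined over $\overline{\mathbb F}_p$, with the following property. Let $Y$ be a normal variety with a dominant morphism to $S$, or a smooth variety with a dominant rational map to $S$. Then for every $\ell\ne p$, the group $\pi^\ell(Y)$ is not of discrete origin.*

One might still hope that étale homotopy types are finitely dominated, that is, retracts of completed finite complexes. One might also hope that finiteness holds locally. The second theorem excludes both. Put $m=p^4-1$ and
$$U=\{(x,y)\in\mathbb A^2:\ (1-x^m)(1-y^m)(y-x)(y-x^p)\ne0\}.$$

**Theorem B.** *Let $Y\to U$ be a dominant morphism of varieties, and let $\ell\neq p$. Then $\pi^\ell(Y)\to\pi^\ell(U)$ does not factor through a pro-$\ell$ group of discrete origin. In particular, $\pi^\ell(Y)$ is not a retract of such a group.*

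**Corollary C.** *Let $X$ be any variety of dimension at least $2$. Every closed point of $X$ has an open neighbourhood $X_0$ with the following property. For every variety $Y$ with a dominant morphism to $X_0$, and every $\ell\ne p$, neither the pro-$\ell$ nor the prime-to-$p$ étale homotopy type of $Y$ is a retract of the corresponding completion of a finite CW complex.*

*Proof.* Choose algebraically independent functions $x,y$ regular at the point. After adding constants, they map a neighbourhood $X_0$ dominantly to $U$. A retraction from a completed finite complex would make $\pi^\ell(Y)$ a retract of a group of discrete origin. ∎

Corollary C applies to all nonempty open subsets of $X_0$, even when $X=\mathbb A^2$. Dimension two is the least possible, since smooth curves satisfy Grothendieck's expectation.

For $Y$ as in either theorem, $\pi^\ell(Y)$ is not the pro-$\ell$ fundamental group of any complex variety or any compact manifold. By specialization [SGA1, XIII], $Y$ therefore has no smooth compactification with normal crossings boundary, possibly empty, that lifts to characteristic zero together with its boundary. In particular, Theorem A strengthens the existence theorems of both [ESS] and [vD].

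The finite domination that fails here is the geometric one. The analogous condition on étale cochains is automatic: for a Galois étale cover $X'\to X$ of proper varieties with group $\pi$, the complex $R\Gamma(X',\mathbb F_\ell)$ is perfect over $\mathbb F_\ell[\pi]$ [SGA4½, Rapport, 4.9]. We do not decide whether geometric finite domination can fail for a smooth *projective* variety.

### Method and credits

The representation varieties of a finitely generated group are algebraic. Hence an $\ell$-adic family of representations extends along its Zariski closure. We show that geometry restricts these extra deformations, and this forces rational structures on the cohomology of certain curves.

The argument for maps to curves adapts ideas on cohomology jump loci from Beauville [Be] and Dimca–Papadima–Suciu [DPS]. The proof of Theorem A ends with Serre's observation that the quaternion algebra of a supersingular elliptic curve has no two-dimensional rational representation. We encode endomorphisms by subspaces, as in Voisin [Vo] and [HZ].

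For Theorem B we detect boundary curves by commuting elements, in the spirit of Bogomolov [Bo]. The graph of Frobenius was used for non-liftability in [AZ]. Here it forces a bound on the denominators of Frobenius slopes in a tower of curves, and Jacobi sums violate that bound.

## 2. Preliminaries

Homomorphisms and cochains of profinite groups are continuous, and base points are suppressed. For a profinite group $G$, put $H^1(G)=\operatorname{Hom}(G,\mathbb Q_\ell)$. We write $H^1(Y)=H^1(\pi_1(Y))$ for a variety, and $H^1(F)=H^1(\mathrm{Gal}_F)$ for a field with absolute Galois group $\mathrm{Gal}_F$.

A class $\alpha\in H^1(G)$ is *small* if its values lie in $\ell^2\mathbb Z_\ell$. It then defines a character $\exp\alpha:G\to\mathbb Z_\ell^\times$, which determines $\alpha$. For a character $\chi$, we write $H^i(G,\chi)$ for cohomology with coefficients in $\mathbb Q_\ell(\chi)$.

We use the following standard facts [SGA1, SGA4½].

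**(F1)** For normal $Y$, the map $\mathrm{Gal}_{k(Y)}\to\pi_1(Y)$ is onto. A dominant morphism of normal varieties has open image on Galois groups and on fundamental groups, so it is injective on $H^1$. For a curve $D$, the map $\mathrm{Gal}_{k(D\times D)}\to \mathrm{Gal}_{k(D)}^2$ is onto.

**(F2)** A connected scheme of finite type over a separably closed field of characteristic $p$ has finite $H^1(-,\mathbb F_\ell)$. Hence its $\pi^\ell$ is topologically finitely generated.

**(F3)** Let $Z$ be a prime divisor on a smooth surface $X$, with inertia and decomposition groups $\mathcal I\subset\mathcal D\subset\mathrm{Gal}_{k(X)}$. Then $\mathcal D/\mathcal I=\mathrm{Gal}_{k(Z)}$. The group $\mathcal I$ is an extension of $\mathbb Z_\ell(1)$ by a group of pro-order prime to $\ell$, and $\mathcal D$ acts trivially on $\mathbb Z_\ell(1)$. If a morphism from $X$ to a curve $D$ is nonconstant on $Z$, then $\mathcal D\to\mathrm{Gal}_{k(D)}$ kills $\mathcal I$ and induces the map given by $Z\to D$.

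**(F4)** Let $C$ be a smooth projective curve of genus $g$, and let $\alpha\in H^1(C)$ be small and nonzero. Then $H^i(C,\exp\alpha)=0$ for $i\ne1$, and $H^1(C,\exp\alpha)=H^1(\pi^\ell(C),\exp\alpha)$ has dimension $2g-2$.

**(F5)** An open normal subgroup of the pro-$\ell$ completion of a discrete or profinite group is the pro-$\ell$ completion of its preimage.

**Germs.** For a profinite group $\mathcal G$, a *germ* is an element of $\varinjlim H^1(\mathcal G')$, the limit being over open subgroups. The transition maps are injective. The group $\mathcal G$ acts on germs by conjugation, with finite orbits. By transfer, the invariant germs are exactly $H^1(\mathcal G)$. Averaging over orbits gives a linear projection $\mathrm{av}$ onto $H^1(\mathcal G)$.

A germ *kills* a closed subgroup $\mathcal N$ if it vanishes on an open subgroup of $\mathcal N$. Since $\mathbb Q_\ell$ is torsion-free, it then vanishes on $\mathcal N\cap\mathcal G'$ whenever it is defined on $\mathcal G'$. If $\mathcal N$ is normal, the germs killing $\mathcal N$ form a $\mathcal G$-stable subspace, and
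$$\mathcal N\text{ fixes every germ that kills }\mathcal N.\tag{2.1}$$
Indeed, we may take $\mathcal G'$ normal, and then $[\mathcal N,\mathcal G']\subset\mathcal N\cap\mathcal G'$.

## 3. Rational hulls

Let $\Gamma$ be a finitely generated group with pro-$\ell$ completion $\Pi$. For $r\ge1$ put $\Lambda=(\Gamma^{\rm ab})^r$. Then
$$H^1(\Pi)^r=\operatorname{Hom}(\Lambda,\mathbb Q)\otimes\mathbb Q_\ell .$$
The **hull** $\overline L$ of a subspace $L\subset H^1(\Pi)^r$ is the smallest subspace defined over $\mathbb Q$ that contains $L$. It is the annihilator of
$$\Lambda_L=\{\lambda\in\Lambda:\alpha(\lambda)=0\text{ for all }\alpha\in L\}.$$
A linear map $u$ defined over $\mathbb Q$ satisfies $u(\overline L)\subset\overline{u(L)}$.

Let $\mathbf B$ be a closed subgroup of a general linear group over $\mathbb Q_\ell$. Then $\operatorname{Hom}(\Gamma,\mathbf B)$ is an affine $\mathbb Q_\ell$-scheme of finite type. Its $\mathbb Q_\ell$-points contain $\mathcal R=\operatorname{Hom}(\Pi,\mathbf B(\mathbb Q_\ell))$.

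In the $\ell$-adic topology, $\mathcal R$ is open, and evaluation at each element of $\Pi$ is continuous on $\mathcal R$. To see this, let $\rho\in\mathcal R$ and choose a $\rho$-stable lattice. If $\rho'\equiv\rho\pmod{\ell^j}$ on generators of $\Gamma$, with $j\geq1$, then $\rho'(\Gamma)$ lies in a pro-$\ell$ group. So $\rho'$ extends to $\Pi$, and the congruence holds on all of $\Pi$.

**Lemma 3.1.** *Let $\delta:\mathbf B\to\mathbb G_m^r$ be a homomorphism and let $\mathcal O\subset\mathcal R$ be open. Let $\Sigma$ be the set of small $\alpha\in H^1(\Pi)^r$ such that $\exp\alpha=\delta\rho$ for some $\rho\in\mathcal O$. If $\Sigma$ contains a nonempty open subset of a subspace $L$, then it contains a nonempty open subset of $\overline L$.*

*Proof.* The set $\Sigma$ contains a coset $\Omega\subset L$ of a lattice $L_0\subset L$ of small classes. The group $\Lambda/\Lambda_L$ is torsion-free, so $T=\operatorname{Hom}(\Lambda/\Lambda_L,\mathbb G_m)$ is a torus. No nontrivial character of $T$ is trivial on the subgroup $\exp L_0$. Hence $\exp L_0$ and its translate $\exp\Omega$ are Zariski dense in $T$.

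For $\alpha\in\Omega$ choose $\rho_\alpha\in\mathcal O$ with $\delta\rho_\alpha=\exp\alpha$. Let $\mathcal X$ be the reduced Zariski closure of these points in $\operatorname{Hom}(\Gamma,\mathbf B)$. Then $\delta$ induces a dominant morphism $\mathcal X\to T$. In characteristic zero, this morphism is smooth on a nonempty Zariski open subset of $\mathcal X$. That subset contains some $\rho_\alpha$.

By the implicit function theorem, $\delta(\mathcal O\cap\mathcal X(\mathbb Q_\ell))$ contains a neighbourhood of $\exp\alpha$ in $T(\mathbb Q_\ell)$. It therefore contains $\exp\beta$ for all $\beta\in\overline L$ near $\alpha$. ∎

**Lemma 3.2.** *Let $N$ be a topologically finitely generated closed normal subgroup of a profinite group $G$. Fix a character $\chi:G\to\mathbb Z_\ell^\times$. For all but finitely many characters $\psi:G/N\to\mathbb Z_\ell^\times$:*

1. *every cocycle $G\to\mathbb Q_\ell(\psi)$ vanishes on $N$;*
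2. *if $\chi|_N\ne1$, then $H^1(G,\chi\psi)=0$.*

*Proof.* The space $H^1(N,\chi)$ is a finite-dimensional representation of $G/N$. Restriction maps $H^1(G,\chi\psi)$ into $(H^1(N,\chi)\otimes\psi)^{G/N}$, which is zero for all but finitely many $\psi$. Applied to the trivial character, this gives (1), because coboundaries then vanish on $N$. If $\chi|_N\neq1$, restriction is injective by the inflation–restriction sequence. This gives (2). ∎

Let $f:Y\to C$ be a dominant morphism from a normal variety to a curve. Define $N_f$ to be the image in $\pi^\ell(Y)$ of $\ker(\mathrm{Gal}_{k(Y)}\to\mathrm{Gal}_{k(C)})$. It is normal by (F1). It is the image of $\pi^\ell$ of a connected component of $Y\times_C\operatorname{Spec}k(C)^{\rm sep}$, so it is topologically finitely generated by (F2).

**Proposition 3.3.** *Suppose that $C$ is smooth and projective of genus at least $2$, and that $f_*$ factors as*
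$$G=\pi^\ell(Y)\xrightarrow{\ s\ }\Pi\xrightarrow{\ u\ }\pi^\ell(C).$$
*Then $s^*\beta$ vanishes on $N_f$ for every $\beta$ in the hull of $L=u^*H^1(C)$.*

*Proof.* Let $\mathbf B$ be the group of matrices $\left(\begin{smallmatrix}z&a\\0&1\end{smallmatrix}\right)$, with $\delta=z$. A homomorphism to $\mathbf B(\mathbb Q_\ell)$ consists of a character $\chi$ and a cocycle with values in $\mathbb Q_\ell(\chi)$. Its image is nonabelian exactly when $\chi\ne1$ and the cocycle is not a coboundary. Let $\mathcal O$ be the open set of $\rho\in\mathcal R$ for which $\rho s(G)$ is nonabelian.

Let $\alpha\in H^1(C)$ be small and nonzero. By (F4), there is a nonzero class in $H^1(\pi^\ell(C),\exp\alpha)$. Both this class and the character remain nontrivial on $G$, because $G$ has open image in $\pi^\ell(C)$. So Lemma 3.1 applies. It gives a nonempty open set $\Omega\subset\overline L$ of small classes such that
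$$H^1(G,\exp s^*\beta)\neq0\qquad\text{for all }\beta\in\Omega.$$

Suppose that $s^*\beta|_{N_f}\ne0$ for some $\beta\in\Omega$. For all $\alpha\in H^1(C)$ near $0$, we have $\beta+u^*\alpha\in\Omega$. The characters $\exp f^*\alpha$ form an infinite set of characters of $G/N_f$. This contradicts Lemma 3.2(2). Hence $s^*\beta|_{N_f}=0$ for all $\beta\in\Omega$, and $\Omega$ spans $\overline L$. ∎

## 4. Proof of Theorem A

Let $E$ be a supersingular elliptic curve over $\overline{\mathbb F}_p$. Then $\operatorname{End}(E)\otimes\mathbb Q$ is a quaternion division algebra. Choose noncommuting $i,j\in\operatorname{End}(E)$; they generate this algebra. Define five homomorphisms $\lambda_\nu:E^2\to E$ by
$$\lambda_\infty(x,y)=y,\qquad \lambda_a(x,y)=x+ay\quad(a=0,1,i,j).$$
For $\mu\ne\nu$, the map $(\lambda_\mu,\lambda_\nu):E^2\to E^2$ is an isogeny. It is an isomorphism if one index is $\infty$.

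Choose a finite separable map $C\to E$, with $C$ smooth and projective of genus at least $2$. Pulling it back along the $\lambda_\nu$ gives five finite extensions of the function field of $E^2$. Let $S$ be a smooth projective model of a compositum of these extensions. It exists by resolution of surface singularities. Now extend scalars to $k$.

Put $\mathcal G=\mathrm{Gal}_{k(E^2)}$, and let $\mathcal N_\nu$ be the kernel of $\lambda_{\nu*}:\mathcal G\to\mathrm{Gal}_{k(E)}$. By (F1), $\mathcal N_\mu\mathcal N_\nu$ is open for $\mu\ne\nu$, and it equals $\mathcal G$ if one index is $\infty$. In particular, a germ killing two different $\mathcal N_\nu$ is zero.

The next lemma says that finite covers create no new linear relations among three of these fibrations. It is an analogue of the classical bound on the rank of a planar three-web.

**Lemma 4.1.** *Let $\nu,\mu,\kappa$ be distinct, with $\infty\in\{\nu,\kappa\}$. Let $\beta_\nu,\beta_\mu,\beta_\kappa$ be germs killing $\mathcal N_\nu,\mathcal N_\mu,\mathcal N_\kappa$ respectively. If $\beta_\nu=\beta_\mu+\beta_\kappa$, then $\beta_\nu\in\lambda_\nu^*H^1(E)$.*

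*Proof.* For $g\in\mathcal N_\kappa$, (2.1) gives $g\beta_\nu-\beta_\nu=g\beta_\mu-\beta_\mu$. This germ kills $\mathcal N_\nu$ and $\mathcal N_\mu$, so it is zero. Thus $\beta_\nu$ is fixed by $\mathcal N_\kappa\mathcal N_\nu=\mathcal G$. It follows that $\beta_\nu=\lambda_\nu^*\alpha$ for some $\alpha\in H^1(k(E))$.

Let $z\in E(k)$. Both $\lambda_\mu$ and $\lambda_\kappa$ are nonconstant on the curve $\lambda_\nu^{-1}(z)$. By (F3), an inertia group $\mathcal I$ of this curve lies in $\mathcal N_\mu\cap\mathcal N_\kappa$. So $\beta_\nu$ kills $\mathcal I$. Since $\lambda_\nu$ is smooth, $\mathcal I$ maps onto the tame inertia group at $z$. Hence $\alpha$ is unramified at every $z$, so $\alpha\in H^1(E)$. ∎

Let $Y$ be as in Theorem A. A rational map from a smooth variety to an abelian variety is a morphism, and $C$ embeds in its Jacobian. So there are dominant morphisms $h:Y\to E^2$ and $f_\nu:Y\to C$, with $f_\nu$ lifting $\lambda_\nu h$.

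Suppose that $\pi^\ell(Y)$ is the completion of a finitely generated group. This gives $H^1(Y)$ a rational structure. Put
$$W_\nu=h^*\lambda_\nu^*H^1(E)\subset H^1(Y).$$

*Each $W_\nu$ is defined over $\mathbb Q$.* We have $W_\nu\subset f_\nu^*H^1(C)$. By Proposition 3.3 with $s=\mathrm{id}$, every class in $\overline{W_\nu}$ vanishes on $N_{f_\nu}$. Equivalently, it vanishes on the preimage of $\mathcal N_\nu$ in $\mathrm{Gal}_{k(Y)}$. It therefore descends to the open image of $\mathrm{Gal}_{k(Y)}$ in $\mathcal G$, and defines a germ killing $\mathcal N_\nu$.

Given $\nu$, choose $\mu,\kappa$ as in Lemma 4.1. Since $(\lambda_\mu,\lambda_\kappa)$ is an isogeny, $W_\nu\subset W_\mu+W_\kappa$. Hence $\overline{W_\nu}\subset\overline{W_\mu}+\overline{W_\kappa}$. Lemma 4.1 now gives $\overline{W_\nu}=W_\nu$.

*The contradiction.* Identify $h^*H^1(E^2)=W_0\oplus W_\infty$ with $H^1(E)\oplus H^1(E)$. For $a=1,i,j$, we have
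$$W_a=\{(\alpha,a^*\alpha):\alpha\in H^1(E)\}.$$
So $W_a$ is the graph of an isomorphism $T_a:W_0\to W_\infty$ defined over $\mathbb Q$. The operators $T_1^{-1}T_i=i^*$ and $T_1^{-1}T_j=j^*$ therefore preserve the rational form of $W_0$, which has dimension two. They generate a division algebra of dimension four over $\mathbb Q$. Such an algebra has no module of dimension two. This proves Theorem A. ∎

## 5. Detecting the diagonal and the graph of Frobenius

Let $D$ be a smooth projective curve of genus $g\ge2$ defined over $\mathbb F_p$. Let $\phi:D\to D$ be its $k$-linear Frobenius. For $\theta\in\{\mathrm{id},\phi\}$, let $Z_\theta=\{(x,\theta x)\}\subset D\times D$. Since $\theta$ is a universal homeomorphism, it induces isomorphisms on étale cohomology.

In this section, $\mathbf B$ is the group of block matrices
$$\begin{pmatrix}z_1&a&c\\0&I_{2g-2}&b\\0&0&z_2\end{pmatrix},\qquad \delta=(z_1,z_2)\in\mathbb G_m^2 .$$
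Writing out the matrix product shows that a homomorphism to $\mathbf B(\mathbb Q_\ell)$ with $\delta=(\chi_1,\chi_2)$ amounts to the following data:

* cocycles $a_j$ with values in $\mathbb Q_\ell(\chi_1)$, for $1\le j\le 2g-2$;
* cocycles $b_j'=b_j\chi_2^{-1}$ with values in $\mathbb Q_\ell(\chi_2^{-1})$;
* a cochain $c'=c\chi_2^{-1}$ with values in $\mathbb Q_\ell(\chi_1\chi_2^{-1})$ such that $dc'=-\sum_j a_j\cup b'_j$.

**Lemma 5.1.** *Let $\alpha\in H^1(D)$ be small and nonzero. There is a homomorphism*
$$\rho:\pi^\ell(D\times D\setminus Z_\theta)\to\mathbf B(\mathbb Q_\ell),\qquad \delta\rho=(\exp \mathrm{pr}_1^*\theta^*\alpha,\ \exp\mathrm{pr}_2^*\alpha),$$
*whose restriction to inertia along $Z_\theta$ induces an injection of $\mathbb Z_\ell(1)$.*

*Proof.* Put $\chi=\exp\alpha$, $\chi_1=\mathrm{pr}_1^*\theta^*\chi$, $\chi_2=\mathrm{pr}_2^*\chi$ and $\eta=\chi_1\chi_2^{-1}$. We trivialize Tate twists. The local system $\eta$ is trivial on $Z_\theta$, so there is a Gysin class
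$$[Z_\theta]\in H^2(D\times D,\eta)=H^1(D,\theta^*\chi)\otimes H^1(D,\chi^{-1}).$$
The equality follows from the Künneth formula and (F4). This class vanishes on the complement of $Z_\theta$.

The class is nonzero. Indeed, it is Poincaré dual to restriction to $Z_\theta$, which is the pairing
$$H^1(D,\theta^*\chi^{-1})\otimes H^1(D,\chi)\to H^2(D,\mathbb Q_\ell),\qquad v\otimes w\mapsto v\cup\theta^*w.$$
This is a perfect pairing of nonzero spaces.

Write $[Z_\theta]=\sum_{j=1}^{2g-2}a_j\cup b_j'$, with cocycles $a_j,b'_j$ on $\pi_1(D\times D)$. For any variety, the map from $H^2$ of the fundamental group to étale $H^2$ is injective. With finite coefficients this follows from the Hochschild–Serre sequence. It passes to $\ell$-adic coefficients because the groups $H^1$ with finite $\ell$-primary coefficients are finite.

So $\sum a_j\cup b_j'$ is a coboundary on $\pi_1(D\times D\setminus Z_\theta)$. This provides $c'$, and hence $\rho$. The image is a compact triangular group with diagonal entries in $1+\ell^2\mathbb Z_\ell$, so it is pro-$\ell$.

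On inertia we have $z_1=z_2=1$ and $a=b=0$. Thus $c$ induces a homomorphism $\mathbb Z_\ell(1)\to\mathbb Q_\ell$, which is either zero or injective. If it were zero, purity of the branch locus would make $\rho$ factor through $\pi_1(D\times D)$. The equation for $c'$ would then give $[Z_\theta]=0$, a contradiction. ∎

Put $W=D\times D\setminus(Z_{\rm id}\cup Z_\phi)$. Let $Y\to W$ be an étale morphism of varieties. Suppose that the induced map factors as
$$G=\pi^\ell(Y)\xrightarrow{\ s\ }\Pi\longrightarrow\pi^\ell(W),$$
where $\Pi$ is the completion of a finitely generated group. The two projections give maps $\iota_1,\iota_2:H^1(D)\to H^1(\Pi)$. Define
$$P_i=\iota_iH^1(D),\qquad R_\theta=\{(\iota_1\theta^*\alpha,\ \iota_2\alpha):\alpha\in H^1(D)\}\subset H^1(\Pi)^2.$$
Then $\overline{R_\theta}\subset\overline{P_1}\oplus\overline{P_2}$.

**Proposition 5.2.** *There are $\mathbb Q_\ell$-linear maps $\epsilon_i:\overline{P_i}\to H^1(k(D))$, for $i=1,2$, such that:*

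1. *$\epsilon_i\iota_i$ is the inclusion $H^1(D)\subset H^1(k(D))$;*
2. *$\epsilon_1(\beta_1)=\theta^*\epsilon_2(\beta_2)$ for both choices of $\theta$ and all $(\beta_1,\beta_2)\in\overline{R_\theta}$.*

*Proof.* Put $\mathcal G=\mathrm{Gal}_{k(D\times D)}$, with open subgroup $\mathcal G'=\mathrm{Gal}_{k(Y)}$. Let $\mathcal N_i$ be the kernel of $\mathrm{pr}_{i*}:\mathcal G\to\mathrm{Gal}_{k(D)}$, and let $N_i$ be the image of $\mathcal N_i\cap\mathcal G'$ in $G$.

For $\beta\in\overline{P_i}$, Proposition 3.3 shows that $s^*\beta$ vanishes on $N_i$. As a germ it therefore kills $\mathcal N_i$, and so does its average. Define $\epsilon_i$ by
$$\mathrm{av}(s^*\beta)=\mathrm{pr}_i^*\epsilon_i(\beta).$$
Property (1) is immediate.

Fix $\theta$. Let $\mathcal D\subset\mathcal G$ be any decomposition group of $Z_\theta$, with inertia group $\mathcal I$. We claim that
$$s^*\beta_1=s^*\beta_2\ \text{ on }\mathcal D\cap\mathcal G'\qquad\text{for all }(\beta_1,\beta_2)\in\overline{R_\theta}.\tag{5.1}$$

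Choose an element of $\mathcal I\cap\mathcal G'$ with nonzero image in $\mathbb Z_\ell(1)$, and let $\gamma$ be its image in $G$. By (F3), $\gamma$ lies in $N_1\cap N_2$ and commutes with the image of $\mathcal D\cap\mathcal G'$.

Let $\mathcal O$ be the open set of $\rho:\Pi\to\mathbf B(\mathbb Q_\ell)$ with $\rho s(\gamma)\ne1$. By Lemma 5.1, Lemma 3.1 applies to $R_\theta$. We obtain a nonempty open set $\Omega\subset\overline{R_\theta}$ of small classes such that each $\beta\in\Omega$ satisfies $\exp\beta=\delta\rho_\beta$ for some $\rho_\beta\in\mathcal O$.

For $\beta\in\Omega$, the character $\chi_i=\exp s^*\beta_i$ is trivial on $N_i$. Each linear map $\beta\mapsto s^*\beta_i$ is nonzero, as it is nonzero on $R_\theta$. Remove finitely many proper affine subspaces from $\Omega$, so that $\chi_1$ and $\chi_2^{-1}$ avoid the exceptions in Lemma 3.2(1) for $N_1$ and $N_2$ respectively. The set $\Omega$ remains open and nonempty.

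Now the $a$-block of $\rho_\beta s$ vanishes on $N_1$, and its $b$-block vanishes on $N_2$. Therefore
$$\rho_\beta s(\gamma)=\begin{pmatrix}1&0&c\\0&I&0\\0&0&1\end{pmatrix}\quad\text{with }c\ne0 .$$
Conjugation by an element of $\mathbf B$ multiplies $c$ by $z_1/z_2$. Since $\gamma$ commutes with the image of $\mathcal D\cap\mathcal G'$, we get $\chi_1=\chi_2$ on that group. This proves (5.1) on $\Omega$, and hence on its span $\overline{R_\theta}$.

By (5.1), the germ $s^*\beta_1-s^*\beta_2$ kills every decomposition group of $Z_\theta$. These groups form a conjugacy class. So the average $\mathrm{pr}_1^*\epsilon_1(\beta_1)-\mathrm{pr}_2^*\epsilon_2(\beta_2)$ kills them too. Identify $Z_\theta$ with $D$ by $\mathrm{pr}_1$, so that $\mathrm{pr}_2$ becomes $\theta$. Then (F3) gives (2). ∎

## 6. Frobenius slopes

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$ and a valuation $v$ on $\overline{\mathbb Q}$ with $v(p)=1$. The *slopes* of an operator with algebraic eigenvalues are the valuations of its nonzero eigenvalues.

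### 6.1. Rational structures bound denominators

**Lemma 6.1.** *Let $K=\mathbb Q(\zeta)$, where $\zeta$ is a root of unity of order prime to $p$, and let $\sigma(\zeta)=\zeta^p$. Let $M$ be a $K$-vector space of dimension at most $r$. Let $t$ be a $\mathbb Q$-linear endomorphism of $M$ with $c\,t=t\,\sigma(c)$ for all $c\in K$. Then every slope of $t$ lies in $\frac1{r!}\mathbb Z$.*

*Proof.* The automorphism $\sigma$ fixes each prime $\mathfrak p$ of $K$ over $p$. So $t$ preserves each summand of $M\otimes\mathbb Q_p=\bigoplus M_{\mathfrak p}$. Given a slope $\lambda$, choose $\mathfrak p$ such that the slope-$\lambda$ part $M'$ of $M_\mathfrak p$ is nonzero.

Let $f$ be the order of $\sigma$. Then $t^f$ is $K_\mathfrak p$-linear, and $M'$ is its slope-$f\lambda$ part. Hence $M'$ is a $K_\mathfrak p$-subspace, of some dimension $r'\le r$.

Let $\Delta\in K_\mathfrak p^\times$ be the determinant of the matrix of the semilinear map $t$ in a basis of $M'$. Then $\det_{K_\mathfrak p}(t^f|M')=\prod_{i=0}^{f-1}\sigma^{-i}(\Delta)$. Taking valuations gives $r'\lambda=v(\Delta)$. This is an integer because $K_\mathfrak p/\mathbb Q_p$ is unramified. ∎

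### 6.2. A tower with unbounded denominators

Recall that $m=p^4-1$. For a power $n$ of $\ell$, let $D_n$ be the smooth projective model of
$$x^m+w^n=1.$$
Its genus is at least $2$ when $n>1$. The group $\mu_n$ acts on $w$, and Frobenius is $\phi(x,w)=(x^p,w^p)$. For $n>1$, let $H_n\subset H^1(D_n)$ be the kernel of averaging over $\mu_\ell$. Then $H^1(D_n)=H_n\oplus H^1(D_{n/\ell})$, compatibly with $\phi^*$.

**Proposition 6.2.** *Let $N\geq1$. For every sufficiently large power $n$ of $\ell$, the operator $\phi^*$ on $H_n$ has a slope outside $\frac1N\mathbb Z$.*

*Proof.* For $x\in\mathbb Q/\mathbb Z$ of order prime to $p$, put $B(x)=\{x\}-\frac12$ if $x\ne0$, and $B(0)=0$. Here $\{x\}$ is the fractional part. Let $b(x)$ be the average of $B$ over the orbit $x,px,p^2x,\dots$. Then $|b|\le\frac12$. The usual distribution relation for $B$ gives
$$\sum_{z\in\frac1d\mathbb Z/\mathbb Z}b(x+z)=b(dx)\qquad(p\nmid d).\tag{6.1}$$

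Let $m'$ be the prime-to-$\ell$ part of $m$. If $\ell$ is odd, $m'$ is divisible by $p^2-1$ or by $p^2+1$. If $\ell=2$, it is divisible by $(p^2+1)/2$. In either case $m'>1$.

*Step 1: a formula for slopes.* Choose $q=p^f\equiv1\pmod{mn}$. By Weil [We], the eigenvalues of $(\phi^*)^f$ on $H^1(D_n)$ are the negatives of the Jacobi sums $J(\chi,\chi')$ over $\mathbb F_q$. Here $\chi^m=\chi'^{\,n}=1$, and $\chi,\chi',\chi\chi'$ are all nontrivial. Comparing with $D_{n/\ell}$, the eigenvalues on $H_n$ are those for which $\chi'$ has exact order $n$.

Let $\omega$ be the Teichmüller character. Take $\chi=\omega^{-(q-1)x}$ and $\chi'=\omega^{-(q-1)y}$. Stickelberger's theorem [Wa, §§6.1–6.2] gives
$$v(J(\chi,\chi'))=\sum_{i=0}^{f-1}\big(\{p^ix\}+\{p^iy\}-\{p^i(x+y)\}\big).$$
So for nonzero $x\in\frac1{m'}\mathbb Z/\mathbb Z$ and $y$ of order $n$, one slope on $H_n$ is
$$\tfrac12+b(x)+\big(b(y)-b(x+y)\big).\tag{6.2}$$

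*Step 2: the last term is small.* Let $P$ be the closure of the subgroup generated by $p$ in $\mathcal U=(\mathbb Z/m')^\times\times\mathbb Z_\ell^\times$. It is open, so it contains $1\times(1+n_0\mathbb Z_\ell)$ for some power $n_0>1$ of $\ell$.

Let $n\ge n_0$, let $x\in\frac1{m'}\mathbb Z/\mathbb Z$, and let $y$ have order $n$. Since $b$ is $P$-invariant, it is constant on $x+y+\frac{n_0}{n}\mathbb Z/\mathbb Z$. By (6.1), $|b(x+y)|\le n_0/(2n)$. This also applies to $x=0$, so
$$|b(y)-b(x+y)|\le n_0/n.\tag{6.3}$$

*Step 3: an odd Dirichlet character.* We have $-1\notin P$, because the powers of $p$ modulo $m$ are $1,p,p^2,p^3$, all less than $m-1$.

Also $1\times\mathbb Z_\ell^\times\not\subset P$. Otherwise $p^o$ would topologically generate $\mathbb Z_\ell^\times$, where $o$ is the order of $p$ modulo $m'$. For $\ell=2$, the group $\mathbb Z_\ell^\times$ is not procyclic. For odd $\ell$, the number $o$ is even, since $p$ has order $2$ modulo $p^2-1$ and order $4$ modulo $p^2+1$. A square cannot generate $\mathbb Z_\ell^\times$.

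The character group of $\mathcal U/P$ is not the union of two proper subgroups. So it contains a character that is nontrivial both on $-1$ and on $1\times\mathbb Z_\ell^\times$. The associated primitive Dirichlet character $\psi$ is odd and satisfies $\psi(p)=1$. Its conductor is $c=c'\ell^j$, with $c'\mid m'$ and $\ell\le\ell^j\le n_0$. Since $\psi(p)=1$,
$$\sum_{u\in(\mathbb Z/c)^\times}\psi(u)\,b(u/c)=\sum_{u\in(\mathbb Z/c)^\times}\psi(u)\,B(u/c)=B_{1,\psi}\neq0.\tag{6.4}$$
The last assertion is the classical nonvanishing of the first Bernoulli number of an odd primitive character [Wa, Chapter 4].

*Step 4: the last term of (6.2) is sometimes nonzero.* Let $n\geq n_0$. Suppose that $b(x+y)=b(y)$ for all $x\in\frac1{m'}\mathbb Z/\mathbb Z$ and all $y$ of order $n$. Summing over $x$ gives $b(m'y)=m'b(y)$. Choose $y$ of order $n$ with $|b(y)|$ maximal. Since $m'y$ also has order $n$ and $m'>1$, this maximum is zero. Thus $b$ vanishes on all elements of order $c'n$.

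If $z$ has order $c'\ell^i$ with $i\ge1$, then every solution of $\ell z'=z$ has order $c'\ell^{i+1}$. By (6.1) and descending induction on $i$, the function $b$ vanishes on all elements of order $c$. This contradicts (6.4).

So for each $n\ge n_0$ there are $x,y$ with $b(y)-b(x+y)\neq0$, and necessarily $x\ne0$. Replace $N$ by a multiple such that the finitely many numbers $\frac12+b(x)$ lie in $\frac1N\mathbb Z$. For $n>Nn_0$, (6.3) shows that the slope (6.2) is not in $\frac1N\mathbb Z$. ∎

## 7. Proof of Theorem B

Suppose there is a factorization
$$\pi^\ell(Y)\longrightarrow\Pi\longrightarrow\pi^\ell(U),$$
where $\Pi$ is the pro-$\ell$ completion of a group $\Gamma$ with $d$ generators. We will bound the denominators of the slopes on $H_n$ independently of $n$.

**Step 1: reduction to an étale morphism.** Replace $Y$ by the closure of a closed point of the generic fibre of $Y\to U$. The factorization persists. Over a suitable dense open subset of $U$, the morphism is now a finite universal homeomorphism followed by a finite étale map. Universal homeomorphisms preserve $\pi_1$. So we may assume that $Y\to U$ is étale.

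**Step 2: the tower.** For a power $n$ of $\ell$, let $U_n\subset D_n\times D_n$ be the preimage of $U$. It is the connected $\mu_n^2$-torsor over $U$ obtained by taking $n$-th roots of $1-x^m$ and $1-y^m$. By the definition of $U$, it avoids the diagonal and the graph of $\phi$.

These torsors give a surjection $\pi^\ell(U)\to\mathbb Z_\ell(1)^2$. The image of $\Pi$ contains that of $\pi^\ell(Y)$, which is open. So it contains $e\,\mathbb Z_\ell(1)^2$ for some fixed power $e$ of $\ell$.

Fix $n>e$, and put $A=\mu_{n/e}$. Let $Q$ be the image of $\Pi\to\mu_n^2$. It contains $A\times A$ with index at most $e^2$. Let $\Pi_n$ be the kernel, and let $\Gamma_n$ be its preimage in $\Gamma$. By (F5), $\Pi_n$ is the completion of the finitely generated group $\Gamma_n$. For a connected component $Y_n$ of $Y\times_UU_n$, we get a factorization
$$\pi^\ell(Y_n)\longrightarrow\Pi_n\longrightarrow\pi^\ell(U_n).$$
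Proposition 5.2 therefore applies to $D_n$, $Y_n$ and $\Pi_n$. We use its maps $\iota_i$ and $\epsilon_i$.

**Step 3: rational spaces of bounded rank.** Put $\mathcal E=\operatorname{Hom}(\Gamma_n,\mathbb Q)$. The abelian group $Q$ acts on $\mathcal E$ by conjugation. We choose the convention that matches pullback by deck transformations on $H^1(U_n)$.

The $Q$-module $\mathcal E$ embeds in $\mathbb Q[Q]^d$. Indeed, write $\Gamma$ as a quotient of a free group of rank $d$. Then $\mathcal E$ embeds in the first cohomology of a $Q$-cover of a wedge of $d$ circles. That cohomology is a quotient of the module $\mathbb Q[Q]^d$ of cellular $1$-cochains, and hence is a direct summand of it.

Let $K\cong\mathbb Q(\zeta_{n/e})$ be the factor of $\mathbb Q[A]$ on which $A$ acts faithfully. Let $\sigma$ be its automorphism induced by $\zeta\mapsto\zeta^p$. Since $\mu_\ell\subset A$, the space $H_n$ is exactly the $K$-isotypic part of $H^1(D_n)$. The identity $\phi\circ\zeta=\zeta^p\circ\phi$ gives
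$$c\,\phi^*=\phi^*\sigma(c)\quad\text{on }H_n\qquad(c\in K).\tag{7.1}$$

Let $V_i\subset\mathcal E$ be the space of rational points of the hull of $\iota_i(H_n)$. The $i$-th factor of $A\times A$ acts on $V_i$ through $K$, and the other factor acts trivially. As an $(A\times A)$-module, $\mathcal E$ embeds in $\mathbb Q[A\times A]^{de^2}$. So $\dim_KV_i\le de^2$. With $V=V_1\oplus V_2$, we have
$$\dim_KV\le 2de^2.\tag{7.2}$$

For $\theta\in\{\mathrm{id},\phi\}$, let $L_\theta\subset V_1\oplus V_2$ be the space of rational points of the hull of
$$\{(\iota_1\theta^*\alpha,\ \iota_2\alpha):\alpha\in H_n\}.$$
The space $L_{\rm id}$ is stable under $(v_1,v_2)\mapsto(cv_1,cv_2)$ for $c\in K$. By (7.1), $L_\phi$ is stable under $(v_1,v_2)\mapsto(cv_1,\sigma(c)v_2)$.

**Step 4: a rational Frobenius module.** Let $M$ be the quotient of $\mathbb Q[t]\otimes_\mathbb QV$ by the $\mathbb Q[t]$-submodule generated by
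$$v_1-v_2\quad\big((v_1,v_2)\in L_{\rm id}\big),\qquad\quad v_1-tv_2\quad\big((v_1,v_2)\in L_\phi\big).$$
Let $K$ act by $c\,(t^j\otimes v)=t^j\otimes\sigma^j(c)v$. By Step 3 this preserves the relations. So $K$ acts on $M$, and $c\,t=t\,\sigma(c)$.

Let $M_0$ be the $\mathbb Q[t]$-torsion submodule of $M$. If $f$ is the order of $\sigma$, then $M_0$ is also the $\mathbb Q[t^f]$-torsion submodule. Since $t^f$ is $K$-linear, $M_0$ is a $K$-subspace.

The module $M$ has a presentation with $\dim_\mathbb QV$ generators whose matrix has entries of degree at most one. By Smith normal form, $\dim_\mathbb QM_0$ is the degree of the greatest common divisor of the nonzero minors of largest size. Hence $\dim_\mathbb QM_0\le\dim_\mathbb QV$. By (7.2), $\dim_KM_0\le2de^2$. Lemma 6.1 now gives
$$\text{every slope of }t\text{ on }M_0\text{ lies in }\tfrac1{(2de^2)!}\mathbb Z.\tag{7.3}$$

**Step 5: $H_n$ embeds in $M_0\otimes\mathbb Q_\ell$.** Define $\iota:H_n\to M\otimes\mathbb Q_\ell$ by $\iota(\alpha)=[\iota_1\alpha]=[\iota_2\alpha]$. The second family of relations gives
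$$\iota(\phi^*\alpha)=[\iota_1\phi^*\alpha]=t[\iota_2\alpha]=t\,\iota(\alpha).$$

By Proposition 5.2(2), the rule
$$t^j\otimes v_i\longmapsto(\phi^*)^j\epsilon_i(v_i)\qquad(v_i\in V_i\otimes\mathbb Q_\ell)$$
kills both families of relations. It defines a map $M\otimes\mathbb Q_\ell\to H^1(k(D_n))$. By Proposition 5.2(1), its composite with $\iota$ is the inclusion of $H_n$. So $\iota$ is injective.

The image of $\iota$ is finite-dimensional and $t$-stable, so it consists of torsion elements. Since $M$ is the direct sum of $M_0$ and a free $\mathbb Q[t]$-module, this image lies in $M_0\otimes\mathbb Q_\ell$.

Thus every eigenvalue of $\phi^*$ on $H_n$ is an eigenvalue of $t$ on $M_0$. By (7.3), all slopes on $H_n$ lie in $\frac1{(2de^2)!}\mathbb Z$, for every power $n>e$ of $\ell$. The numbers $d$ and $e$ do not depend on $n$, so this contradicts Proposition 6.2. Hence no factorization exists.

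Finally, if $\pi^\ell(Y)$ were a retract of a group of discrete origin, every homomorphism out of $\pi^\ell(Y)$ would factor through that group. This completes the proof of Theorem B. ∎

## References

[AZ] P. Achinger, M. Zdanowicz, *Some elementary examples of non-liftable varieties*, Proc. Amer. Math. Soc. 145 (2017).

[Be] A. Beauville, *Annulation du $H^1$ pour les fibrés en droites plats*, in Complex Algebraic Varieties, Lecture Notes in Math. 1507 (1992).

[Bo] F. Bogomolov, *On two conjectures in birational algebraic geometry*, in Algebraic Geometry and Analytic Geometry (Tokyo, 1990), Springer, 1991.

[DHZ] R. Di, R. Hu, S. Zhang, *A necessary condition for liftings of positive characteristic varieties with finite fundamental groups*, arXiv:2506.07914.

[DPS] A. Dimca, Ş. Papadima, A. Suciu, *Topology and geometry of cohomology jump loci*, Duke Math. J. 148 (2009).

[ESS] H. Esnault, V. Srinivas, J. Stix, *An obstruction to lifting to characteristic 0*, arXiv:2106.08381.

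[Gr] A. Grothendieck, *Pursuing Stacks*, manuscript, 1983, with the letters to L. Breen.

[HW] R. Hu, G. Wang, *$\mathbb Q_p$-homotopy types and applications to topology and algebraic geometry*, arXiv:2608.25389.

[HZ] R. Hu, S. Zhang, *Non-liftable varieties via étale cohomology rings*, arXiv:2607.18588.

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[SGA4½] P. Deligne, *Cohomologie étale*, Lecture Notes in Math. 569.

[vD] R. van Dobben de Bruyn, *A variety that cannot be dominated by one that lifts*, Duke Math. J. 170 (2021); arXiv:1902.07885.

[Vo] C. Voisin, *On the homotopy types of compact Kähler and complex projective manifolds*, Invent. Math. 157 (2004).

[Wa] L. Washington, *Introduction to Cyclotomic Fields*, 2nd ed., Springer, 1997.

[We] A. Weil, *Jacobi sums as "Grössencharaktere"*, Trans. Amer. Math. Soc. 73 (1952).
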